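\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\sg}{\mathsf g}
\newcommand{\sx}{\mathsf x}
\newcommand{\st}{\mathsf t}
\newcommand{\sff}{\mathsf f}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Dynamics near the ground state for mass-critical NLS]
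{Classification of the dynamics near the ground state for the mass-critical
Schr\"odinger equation in dimensions $d\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the focusing mass-critical nonlinear Schr\"odinger equation in dimension $d\ge4$,
with mass slightly above that of the ground state. By the work of Merle and Rapha\"el,
a finite time blow-up either follows the log-log law or is at least as fast as the
pseudo-conformal rate. Which speeds occur in the second case has remained open.

We prove that for $H^2$ data only the pseudo-conformal rate occurs, and that the solution is
then the sum of an explicit minimal mass solution and a convergent remainder. For data with
two derivatives and two moments we deduce a complete list of five possible behaviors.
In particular, global solutions are bounded in $H^1$. No symmetry is imposed. Like the log-log
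theory, the results assume the Merle--Rapha\"el spectral property, which has numerically
assisted proofs for $d\le10$.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing mass-critical nonlinear Schr\"odinger equation on $\R^d$,
\begin{equation}\label{eq:nls}
i\p_tu+\Delta u+f(u)=0,\qquad f(u):=|u|^\alpha u,\qquad \alpha:=\frac4d .
\end{equation}
Each $u_0\in H^1$ gives rise to a unique maximal solution $u\in C([0,T),H^1)$. If $T<\infty$,
then $\|\nabla u(t)\|_2\to\infty$ as $t\to T$. The flow preserves the momentum
$\operatorname{Im}\int\bar u\nabla u$, the mass and the energy,
\[
M(u):=\int|u|^2,\qquad E(u):=\frac12\int|\nabla u|^2-\int F(u),\qquad
F(u):=\frac{|u|^{2+\alpha}}{2+\alpha}.
\]
Translations, phase rotations, Galilean boosts and the scaling
$u\mapsto\la^{-d/2}u(t/\la^2,x/\la)$ map solutions to solutions of the same mass. So does the
pseudo-conformal transformation
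\begin{equation}\label{eq:pc}
\mathcal Cu(t,x):=(1-t)^{-\frac d2}e^{-\frac{i|x|^2}{4(1-t)}}\,
u\Big(\frac t{1-t},\frac x{1-t}\Big),\qquad 0\le t<1 .
\end{equation}

The ground state $Q$ is the unique positive radial $H^1$ solution of $\Delta Q-Q+f(Q)=0$.
By a \emph{soliton} we mean $e^{it}Q$, or its image under translations, phase rotations,
boosts and scaling. Applying \eqref{eq:pc} to $e^{it}Q$ gives, after a shift of time and phase,
\[
S(t,x):=|t|^{-\frac d2}e^{\frac i{|t|}-\frac{i|x|^2}{4|t|}}\,Q\Big(\frac x{|t|}\Big),\qquad t<0 .
\]
This solution blows up at the \emph{pseudo-conformal rate} $\|\nabla S(t)\|_2\simeq|t|^{-1}$.

\subsection{Blow-up near the ground state}
Solutions with $M(u)<M(Q)$ are global \cite{W1} and scatter \cite{Dod}. When $M(u)=M(Q)$,
Merle \cite{Mer} proved that $S$ is the only $H^1$ solution blowing up in finite time, up to
the symmetries. The next range of masses is
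\begin{equation}\label{eq:mass}
\|u_0\|_2\le\|Q\|_2+\eta,\qquad 0<\eta\ll1 ,
\end{equation}
and two kinds of singularity are known there. The first obeys the \emph{log-log law}
\begin{equation}\label{eq:loglog}
\|\nabla u(t)\|_2=(1+o(1))\,\frac{\|\nabla Q\|_2}{\sqrt{2\pi}}
\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{\frac12}.
\end{equation}
It was constructed by Perelman \cite{Per} for $d=1$, and analyzed in depth by Merle and Rapha\"el
\cite{MR1,MR2,MR3,MR4,MR5}. The second kind was found by Bourgain and Wang \cite{BW} for $d=1,2$.
Their solutions are the sum of $S$ and a regular wave. Krieger and Schlag \cite{KS} constructed
a larger family of them for $d=1$, and Merle, Rapha\"el and Szeftel \cite{MRS} proved that the
Bourgain--Wang solutions are unstable.

Rapha\"el \cite{Rap} showed that under \eqref{eq:mass} any blow-up which is not of log-log type satisfies
\begin{equation}\label{eq:lower}
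\|\nabla u(t)\|_2\ge\frac c{T-t}.
\end{equation}
The reverse inequality is the missing piece of the theory. To our knowledge it was not known in
any dimension, even for Schwartz data. It was also unknown whether a global solution
with such data could blow up in infinite time. The full description of the flow near $Q$ is
posed as an open problem in \cite[Section 1.2]{MRS}, and is called a main open problem for
\eqref{eq:nls} in the survey \cite{MMRS}.

\subsection{Main result: rigidity of pseudo-conformal blow-up}
We solve this problem for regular data in dimensions $d\ge4$. The spectral property assumed
below is recalled in Section~\ref{s:MR}.

\begin{thm}[Two blow-up rates]\label{t:main}
Let $d\ge4$ and assume the spectral property. There exists $\eta>0$ such that the following holds.
Let $u_0\in H^2$ satisfy \eqref{eq:mass}, and suppose that $u$ blows up at a time $T<\infty$.
Then either \eqref{eq:loglog} holds, or there is $\ell>0$ such that
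\begin{equation}\label{eq:rate}
\lim_{t\to T}\,(T-t)\|\nabla u(t)\|_2=\frac{\|\nabla Q\|_2}{\ell}.
\end{equation}
In the second case there exist $u^*\in H^1$ and a solution $\tilde S$, obtained from $S$ by
translations, a phase rotation, a boost and a rescaling, such that
\begin{equation}\label{eq:BW}
\lim_{t\to T}\|u(t)-\tilde S(t)-u^*\|_2=0 .
\end{equation}
\end{thm}

\begin{rem}
Thus every blow-up which is not of log-log type has the Bourgain--Wang form. The data are not
assumed to be close to $S$, and $u^*$ is not assumed to vanish at the singular point.
All parameters of $\tilde S$, including its phase, are constant.
\end{rem}

Through \eqref{eq:pc}, Theorem~\ref{t:main} also describes the global solutions.

\begin{thm}[Classification near the ground state]\label{t:class}
Let $d$ and $\eta$ be as in Theorem~\ref{t:main}. Let $u_0\in H^2$ satisfy $|x|^2u_0\in L^2$ and
\eqref{eq:mass}. Then exactly one of the following holds.
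\begin{enumerate}
\item $T<\infty$ and $u$ obeys the log-log law \eqref{eq:loglog}.
\item $T<\infty$ and $u$ satisfies \eqref{eq:rate} and \eqref{eq:BW}.
\item $T=\infty$ and $u$ scatters to a free wave.
\item $T=\infty$, and there are a soliton $R$ and $u_+\in L^2$ with
$\|u(t)-R(t)-e^{it\Delta}u_+\|_2\to0$ as $t\to\infty$.
\item $T=\infty$ and $\mathcal Cu$ obeys the log-log law at time $1$. In this case $u$ spreads slowly:
\[
\int F(u(t))=(1+o(1))\,\frac{\|\nabla Q\|_2^2}{4\pi}\,\frac{\log\log t}t\qquad\text{as }t\to\infty .
\]
\end{enumerate}
If $T=\infty$, then $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$.
\end{thm}

\begin{rem}
All five alternatives occur. Examples of the first four are given by the data $(1+c)Q$ with
$c>0$ small, $S(-1)$, $0$ and $Q$. For the fifth, rescale the first example so that it
blows up at time $1$ and apply $\mathcal C^{-1}$, as in \cite{MRS}.
\end{rem}

\begin{rem}[Related classifications]
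The flow near the ground state was classified by Martel, Merle and Rapha\"el \cite{MMR} for the
critical gKdV equation with decaying data, by Nakanishi and Schlag \cite{NS} for the radial cubic
Schr\"odinger equation on $\R^3$, and by Collot, Merle and Rapha\"el \cite{CMR} for the
energy-critical heat equation in large dimensions. The restriction \eqref{eq:mass} matters:
for $d=2$ and larger masses, Martel and Rapha\"el \cite{MaR} found blow-up faster than that of $S$.
See \cite{KK} for recent work on blow-up rates at general mass.
\end{rem}

\begin{rem}[Low dimensions]
We prove nothing for $d\le3$, or for data that are only in $H^1$. The following heuristic
suggests that the condition $d\ge4$ is not only technical. For $d\ge3$, a smooth remainder acts on
the scale $\la$ of the bubble with a force of order $\la^{d-3}$. This force vanishes in a Lipschitz
way at $\la=0$ exactly when $d\ge4$. For $d=3$ the scale behaves like an elastic ball under a
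time-dependent force, and such a ball can come to rest after infinitely many bounces, even if the
force is smooth \cite{Bal}.
\end{rem}

\subsection{The spectral property and the log-log theory}\label{s:MR}
We write $\ang{w,k}:=\operatorname{Re}\int w\bar k$ and $\La:=\frac d2+y\cdot\nabla$. Let $V:=f'(Q)$
be the real-linear multiplication operator
$V(k_1+ik_2)=(1+\alpha)Q^\alpha k_1+iQ^\alpha k_2$, and set
\[
W(k):=\tfrac12\ang{(y\cdot\nabla V)k,k},\qquad H(k):=\|\nabla k\|_2^2+W(k).
\]

\medskip\noindent\textbf{Spectral property.}
\emph{There is $c>0$ such that $H(k)\ge c\|\nabla k\|_2^2$ for every $k\in H^1$ which is
orthogonal to $Q$, $\La Q$, $y_jQ$, $i\La Q$, $i\La^2Q$ and $i\p_jQ$, $1\le j\le d$.}
\medskip

This is the standing hypothesis of \cite{MR1}--\cite{MR5} and \cite{Rap}. For $d\ge3$ the local
$L^2$ term in its usual formulation is controlled by Hardy's inequality. Numerically assisted
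proofs were given by Fibich, Merle and Rapha\"el \cite{FMR} for $d\le4$, and by Yang, Roudenko and
Zhao \cite{YRZ} for $5\le d\le10$. We make no other spectral assumption. From the log-log theory
we need the following statement.

\begin{thm}[\cite{Rap,MR4}]\label{t:MR}
Assume the spectral property. There exists $\eta>0$ such that every $H^1$ solution which satisfies
\eqref{eq:mass} and blows up at a time $T<\infty$ obeys either \eqref{eq:loglog},
or \eqref{eq:lower} for some $c>0$ and all $t$ close to $T$.
\end{thm}

\subsection{An outline of the proof: a refined mass parameter}
Our argument resembles the method of refined modulation parameters, by which Jendrej and Lawrie \cite{JL} proved
the uniqueness of two-bubble wave maps. That method has three steps. One modulates around an
invariant manifold of exact solutions. One singles out the linear term in the expansion of the
energy. Finally one adds to this term a localized quadratic correction, whose derivative
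cancels the terms of critical size. Corrections of this kind also appear in \cite{RS}.

Here the invariant manifold is $\{G_pQ\}$, where $G_p$ ranges over scalings, translations and
multiplications by phases of degree at most two. It contains the solitons and the copies of $S$.
We write
\[
u=G_p(Q+a\rho+g),
\]
where $\rho$ is a fixed function and $g$ is symplectically orthogonal to the generalized kernel of
the linearized operator. The number $a$ is a multiple of the linear term $\ang{E'(Q),a\rho+g}$.
To leading order, the scale $\la$ and the coefficient $b$ of the quadratic phase solve
\[
(\la^2)_t=-2b,\qquad b_t=-e,\qquad e:=\frac{b^2-4a}{\la^2}.
\]
If $a$ were constant, then $e$ would be constant and $\la^2$ would be a quadratic polynomial.
The conclusion $\la\simeq T-t$ survives if $|a_t|\le\nu(t)\la^4$ with $\nu\in L^1$. However, $a_t$
contains quadratic terms in $g$ which have no sign. For $d=4$ they are of size $\la^2$ even when the
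remainder is smooth.

The correction comes from an operator $\cR=i+\cK$, where $\cK$ is localized, which commutes with
the linearized flow. The conserved quantity $\ang{\cR g,ig}$ plays the role of the mass of the
radiation. It is the quasi-particle number of Bogoliubov theory, and related quantities occur in
Cuccagna's normal forms \cite{Cuc}. Subtracting it from $M(u)$, and adding a term of higher order,
gives a refined parameter $m$ which satisfies the required bound. The importance of cancellations
in the equation for $a$ was already observed in \cite{KS}.

The same operator yields regularity of the remainder up to the blow-up time. The function
$i(Q+a\rho)-\cK g$ represents a rotation of the bubble that leaves the radiation fixed.
We subtract it from the rescaled $\p_tu$, and estimate the difference by Strichartz inequalities.
Working with $\p_tu$, as in Kato's $H^2$ theory \cite{Kato}, lets us handle the rough nonlinearity.
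This step gives the main estimate, Proposition~\ref{p:H2}.

\section{Preliminaries}\label{s:prelim}

From now on $d\ge4$ and the spectral property is assumed. All operators are real-linear. We set
\[
\theta:=\frac2d=\frac\alpha2,\qquad 2^*:=\frac{2d}{d-2},\qquad 2_*:=\frac{2d}{d+2}.
\]
The space $H^j_n$ has the norm $\|\ang y^nk\|_{H^j}$, and $L^q_n$ is defined in the same way.
A quadratic form is \emph{localized} if it is bounded on $L^2_{-n}$ for every $n$.

If $u_0\in H^2$, then $u\in C([0,T),H^2)\cap C^1([0,T),L^2)$, and $\p_tu$ is a solution of the
linearized equation belonging to $L^2_{\rm loc}([0,T),L^{2^*})$; see \cite{Kato,Caz,KT}.
By elliptic regularity, $\Delta u(t)\in L^{2^*}$ for almost every $t$.

For $w\in\mathbb C$ define
\[
N(w):=f(Q+w)-f(Q)-Vw,\qquad N_0(w):=N(w)-f(w).
\]
Since $\alpha\le1$, the map $f'$ is $\alpha$-H\"older. Treating $|w|\le Q/2$ and $|w|\ge Q/2$
separately, we obtain
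\begin{gather}
|f'(Q+w)-V|\lesssim\min(|w|^\alpha,Q^{\alpha-1}|w|),\qquad
|N(w)|\lesssim\min(|w|^{1+\alpha},Q^{\alpha-1}|w|^2),\label{eq:f1}\\
|f'(Q+w)-V-f'(w)|\lesssim Q^\theta|w|^\theta,\qquad |N_0(w)|\lesssim Q^\theta|w|^{1+\theta},\label{eq:f2}\\
|N(w)-\tfrac12f''(Q)(w,w)|\lesssim Q^{\theta-1}|w|^{2+\theta}.\label{eq:f3}
\end{gather}

The linearization of \eqref{eq:nls} around $e^{it}Q$ is $k_s=\cA k$, where
\[
\cL:=-\Delta+1-V,\qquad \cA:=-i\cL=\cA_0+iV,\qquad \cA_0:=i(\Delta-1).
\]
We recall some facts from \cite{W2}. Let $\rho$ be the real radial solution of $\cL\rho=|y|^2Q$.
We have $\cL(iQ)=0$, $\cL\La Q=-2Q$ and
\[
\kappa:=\|yQ\|_2^2=2\ang{\rho,Q}=-\ang{|y|^2Q,\La Q}.
\]
The space
\[
\cN:=\operatorname{span}\{iQ,\ \La Q,\ \p_jQ,\ i|y|^2Q,\ iy_jQ,\ \rho\}
\]
is invariant under $\cA$. Its elements and their derivatives are $O(\ang y^CQ)$, and the form
$\ang{\cdot,i\,\cdot}$ is nondegenerate on it. Let $X$ be the space of all $k$ such that
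$\ang{k,i\chi}=0$ for every $\chi\in\cN$. The projection $P$ onto $X$ along $\cN$ commutes with
$\cA$. Finally,
\begin{equation}\label{eq:coerL}
\ang{\cL k,k}\simeq\|k\|_{H^1}^2\qquad\text{for }k\in X\cap H^1 .
\end{equation}
Hence $\cA$ is skew-adjoint on $X\cap H^1$ for the inner product $\ang{\cL\cdot,\cdot}$.

\subsection{The truncated virial operator}
For $k\in X$ set
\[
\mu_1:=\frac{\ang{k,\La Q}}{\|\La Q\|_2^2},\quad \mu_2:=-\frac{\ang{k,i\La^2Q}}{\|\La Q\|_2^2},\quad
\hat k:=k-\mu_1\La Q-\mu_2\,iQ,\quad B(k):=\|\La Q\|_2^2\,\mu_1\mu_2 .
\]
Then $\hat k$ satisfies the orthogonality conditions of the spectral property, and $k=P\hat k$.
If $k_s=\cA k+J$ with $k,J\in X$, then
\begin{equation}\label{eq:hat}
\hat k_s=\cA\hat k+c_1\La Q+c_2\,iQ+\hat J,\qquad |c_1|+|c_2|\lesssim\|k\|_{L^2_{-2}} .
\end{equation}
Note that $\ang{\La k,\cL k}=H(k)$ and $\ang{\La\hat k,i\La Q}=\ang{\La\hat k,Q}=0$, so that
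$\ang{\La k,ik}=\ang{\La\hat k,i\hat k}+2B(k)$. We differentiate this identity along the
linear flow, using \eqref{eq:hat} with $J=0$. By density, for all $k\in X\cap H^1$,
\begin{equation}\label{eq:coerH}
H(k)-B'(k)\cA k=H(\hat k)\gtrsim\|\nabla k\|_2^2 .
\end{equation}

We truncate $\La$ in the manner of Kowalczyk, Martel and Mu\~noz \cite{KMM}. For $A\gg1$ and $r=|y|$ let
\[
\zeta(r):=\Big(1+\frac{\ang r}A\Big)^{-1},\qquad \varphi(r):=\int_0^r\zeta^2,\qquad
\La_A:=\varphi\,\p_r+\frac12\Big(\varphi'+\frac{d-1}r\varphi\Big).
\]

\begin{lem}\label{l:virial}
Fix $A$ large. If $k_s=\cA k+J$ with $k,J\in X$ and $k\in C(H^1)$, then
\begin{equation}\label{eq:virial}
\frac d{ds}\ang{\La_A\hat k,i\hat k}\ge c\|k\|_{H^1_{-2}}^2-C\|J\|_{L^2_2}^2 .
\end{equation}
Moreover, let $k(s)=\cos(\mu s)k_1+\sin(\mu s)k_2$, $\mu>0$, solve $k_s=\cA k$. Suppose that
$k_1,k_2\in X$ belong to $H^1$, or are of the form $\Delta^{-1}\psi$ with $\psi$ Schwartz. Then $k=0$.
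\end{lem}

\begin{proof}
Put $w:=\zeta\hat k$. We have $\varphi/r\ge\varphi'=\zeta^2$ and
$(\log\zeta)''\ge-A^{-1}\ang r^{-3}$. Integration by parts gives
\[
\ang{\La_A\hat k,-\Delta\hat k}\ge\|\nabla w\|_2^2+\frac12\int(\log\zeta)''|w|^2
+\frac{(d-1)(d-3)}4\int\frac{\varphi-r\varphi'}{r^3}|\hat k|^2 ,
\]
and the last term is nonnegative. Also
$-\ang{\La_A\hat k,V\hat k}=\frac12\ang{\varphi\zeta^{-2}(\p_rV)w,w}$, where
$|\varphi\zeta^{-2}-r|\lesssim A^{-1}\ang r^3$. By Hardy's inequality,
\[
\ang{\La_A\hat k,\cL\hat k}\ge H(w)-CA^{-1}\|\nabla w\|_2^2 .
\]
Since $\hat k=(1+A^{-1}\ang y)w$, the function $w$ satisfies the orthogonality conditions of the
spectral property up to errors $O(A^{-1}\|\nabla w\|_2)$. Hence $H(w)\gtrsim\|\nabla w\|_2^2$.
By Hardy's inequality again, $\|\nabla w\|_2\gtrsim\|\hat k\|_{H^1_{-2}}\gtrsim\|k\|_{H^1_{-2}}$
uniformly in $A$.

Now $\frac12\frac d{ds}\ang{\La_A\hat k,i\hat k}=\ang{\La_A\hat k,i\hat k_s}$, and we insert
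\eqref{eq:hat}. The terms with $c_1,c_2$ would vanish with $\La$ in place of $\La_A$, so they are
$O(A^{-1}\|k\|_{L^2_{-2}}^2)$. The term with $\hat J$ is $O(\|k\|_{H^1_{-2}}\|J\|_{L^2_2})$.
This proves \eqref{eq:virial}.

For the last statement, integrate \eqref{eq:virial} over a period. The computation remains valid
for $k_j=\Delta^{-1}\psi$, because then $|k_j||\nabla k_j|\lesssim\ang y^{3-2d}$ is integrable.
\end{proof}

\begin{lem}[Local decay]\label{l:decay}
On any time interval starting at $s_0$,
\[
\Big\|\int_{s_0}^se^{(s-s')\cA}PJ(s')\,ds'\Big\|_{L^2_sL^2_{-2}}\lesssim\|J\|_{L^2_sL^2_2}.
\]
\end{lem}

\begin{proof}
Let $k$ denote the integral. From \eqref{eq:coerL} and
$\frac d{ds}\ang{\cL k,k}=2\ang{\cL k,PJ}$ we get
\[
\sup_s\|k\|_{H^1}^2\lesssim\|k\|_{L^2_sH^1_{-2}}\|J\|_{L^2_sH^1_2}.
\]
Integrating \eqref{eq:virial}, we find that $J\mapsto k$ is bounded from $L^2_sH^1_2$ to
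$L^2_sH^1_{-2}$. By complex conjugation the same is true backward in time. Since
$\ang{e^{s\cA}Pk,ik'}=\ang{k,ie^{-s\cA}Pk'}$, duality gives the bound from $L^2_sH^{-1}_2$ to
$L^2_sH^{-1}_{-2}$. The lemma follows by interpolation.
\end{proof}

\subsection{Properties of the operator $\cR$}

\begin{lem}\label{l:R}
There is an operator $\cR=i+\cK$, commuting with $P$, such that $\cR=-\cA|\cA|^{-1}$ on
$X\cap H^1$, and $\cK\colon H^j_{-n}\to H^{j+1}_n$ is bounded for all $j\in\mathbb Z$ and $n\ge0$.
\end{lem}

\begin{proof}
The dimension of $\cN$ is even, so there is a linear map $\mathcal J$ on $\cN$ with no real
eigenvalue. Let
\[
\tilde\cA:=\cA P+\mathcal J(1-P)=\cA_0+\mathcal W .
\]
Then $\mathcal W$ maps $H^j_{-n}$ to $H^j_n$. For real $\tau$, the operator $\tilde\cA-\tau$ is a
relatively compact perturbation of the invertible operator $\cA_0-\tau$. It is injective by
skew-adjointness and \eqref{eq:coerL}. Hence $R(\tau):=(\tilde\cA-\tau)^{-1}$ exists, and it is
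$O(\ang\tau^{-1})$ on $H^j$.

The free resolvent $R_0(\tau):=(\cA_0-\tau)^{-1}$ is $O(\ang\tau^{-1})$ on $H^j_{\pm n}$, and
$O(\ang\tau^{-1/2})$ from $H^j_n$ to $H^{j+1}_n$. Therefore
\[
R-R_0=-R_0\mathcal WR_0+R_0\mathcal WR\,\mathcal WR_0
\]
is $O(\ang\tau^{-3/2})$ from $H^j_{-n}$ to $H^{j+1}_n$. Define
$\cR:=\frac1\pi\,\mathrm{p.v.}\!\int_\R R(\tau)\,d\tau$. By the spectral theorem,
$\cR=-\cA|\cA|^{-1}$ on $X\cap H^1$, while the same integral of $R_0$ equals $i$.
\end{proof}

It follows that $\cR\cA=\cA\cR$ and $\cR^2=-1$ on $X$. The quadratic form
\begin{equation}\label{eq:Mdef}
\cM(k):=\ang{\cR k,ik}=\|k\|_2^2+\ang{\cK k,ik}
\end{equation}
equals $\ang{\cL|\cA|^{-1}k,k}$ on $X\cap H^1$. In particular, the bilinear form $\ang{\cR k,ik'}$ is
symmetric on $X$, and $\cM$ is conserved by $e^{s\cA}$. We also introduce
\[
\cT:=\cL+i\cR=i(\cA+\cR)=-\Delta+\cV,\qquad \cV:=-V+i\cK .
\]

\begin{lem}\label{l:T}
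For $k\in X\cap H^1$ we have
\begin{equation}\label{eq:coerT}
\ang{\cT k,k}\gtrsim\|\nabla k\|_2^2 .
\end{equation}
For all $k\in H^1$ and $R\ge1$ we have
\begin{align}
\|k\|_{H^1_{-d}}&\lesssim R\|\cT k\|_{2^*}+R^{1-\frac d2}\|\nabla k\|_2+\|(1-P)k\|_2,\label{eq:ell1}\\
\big\||k|^{1+\alpha}\big\|_{2^*}&\lesssim\|\nabla k\|_2^{3\theta}\|\cT k\|_{2^*}^{1-\theta}
+\|k\|_{H^1_{-d}}^{1+\alpha}.\label{eq:ell2}
\end{align}
\end{lem}

\begin{proof}
We first observe that
\begin{equation}\label{eq:liou}
k\in X\cap H^1_{-d}\quad\text{and}\quad k=\Delta^{-1}\cV k\qquad\Longrightarrow\qquad k=0 .
\end{equation}
Indeed, $\cV k$ is a Schwartz function by elliptic regularity, and $\cA k=-\cR k$. Thus
$\cos(s)k-\sin(s)\cR k$ is a periodic solution to which Lemma~\ref{l:virial} applies.

The essential spectrum of $|\cA|$ on $X\cap H^1$ is $[1,\infty)$. There are no eigenvalues, by
Lemma~\ref{l:virial} and \eqref{eq:coerL}. Hence
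$\ang{\cT k,k}=\ang{\cL(1-|\cA|^{-1})k,k}\ge0$ on $X\cap H^1$. Suppose that $k_n\in X\cap H^1$
satisfy $\|\nabla k_n\|_2=1$ and $\ang{\cT k_n,k_n}\to0$, and let $k$ be a weak limit in $\dot H^1$.
By compactness $\ang{\cV k,k}=-1$. By the Cauchy--Schwarz inequality, $\cT k$ is orthogonal to all
Schwartz functions in $X$, that is, $\cT k\in i\cN$. But also $\cT k\in iX$, so $\cT k=0$.
This contradicts \eqref{eq:liou}, and proves \eqref{eq:coerT}.

Next let $w:=k-\Delta^{-1}\cV k$. Then $\Delta w=-\cT k$ and $\|\nabla w\|_2\lesssim\|\nabla k\|_2$.
The operator $\Delta^{-1}\cV$ is compact on $H^1_{-d}$, so \eqref{eq:liou} implies
\[
\|k\|_{H^1_{-d}}\lesssim\|w\|_{H^1_{-d}}+\|(1-P)k\|_2 .
\]
We split $w$ in frequency and use Bernstein's inequalities. The part with frequencies below $1/R$
is $O(R^{1-d/2}\|\nabla w\|_2)$ in $W^{1,\infty}$. The dyadic piece at frequency $\mu\in[1/R,1]$
is $O(\mu^{d/2-3}\|\Delta w\|_{2^*})$ in $W^{1,\infty}$, and $\mu^{d/2-3}\le\mu^{-1}$.
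The rest is $O(\|\Delta w\|_{2^*})$ in $W^{1,2^*}$. This gives \eqref{eq:ell1}.

Finally let $q:=(1+\alpha)2^*$. We have
$\|\Delta^{-1}\cV k\|_q\lesssim\|\cV k\|_{L^1\cap L^{2^*}}\lesssim\|k\|_{H^1_{-d}}$.
The Gagliardo--Nirenberg inequality gives
$\|w\|_q^{1+\alpha}\lesssim\|w\|_{2^*}^{3\theta}\|\Delta w\|_{2^*}^{1-\theta}$, and \eqref{eq:ell2} follows.
\end{proof}

\section{Refined modulation analysis}\label{s:mod}

In this section and the next, $u$ is a solution as in Theorem~\ref{t:main} which does not obey
\eqref{eq:loglog}. By Theorem~\ref{t:MR}, it satisfies \eqref{eq:lower}. After a rescaling we may
assume that its energy and momentum are at most $1$ in absolute value. We work on an interval
$[t_0,T)$. In this section, $o(1)$ denotes a quantity that is as small as we wish if $\eta$, and
then $T-t_0$, are small enough.

\subsection{Modulation around $G_pQ$}
For $p=(\la,b,\beta,z,\gamma)\in(0,\infty)\times\R\times\R^d\times\R^d\times\R$ define
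\[
G_pv(x):=\la^{-\frac d2}e^{i\gamma+i\phi(y)}v(y),\qquad y:=\frac{x-z}\la,\qquad
\phi(y):=\beta\cdot y-\frac b4|y|^2,\qquad D:=\nabla+i\nabla\phi .
\]
Then $\|\nabla G_pv\|_2=\la^{-1}\|Dv\|_2$. Given a $C^1$ path $p(t)$, introduce the time $s$ by
$ds=\la^{-2}dt$. A direct computation shows that
\begin{equation}\label{eq:conj}
\la^2G_p^{-1}(\p_t-i\Delta)G_p=\p_s-\cA_0-\Omega,\qquad
\Omega:=-i\om_0+\om_1\La+\om_2\cdot\nabla+\tfrac i4\om_3|y|^2-i\om_4\cdot y,
\end{equation}
where
\begin{equation}\label{eq:omega}
\begin{gathered}
\om_0=\gamma_s-1-|\beta|^2-\beta\cdot\om_2,\qquad \om_1=\frac{\la_s}\la+b,\qquad
\om_2=\frac{z_s}\la-2\beta,\\
\om_3=b_s+b^2-2b\om_1,\qquad \om_4=\beta_s+b\beta-\om_1\beta+\tfrac b2\om_2 .
\end{gathered}
\end{equation}
Both $\Omega$ and $i(D^2-\Delta)=-2\beta\cdot\nabla+b\La-i|\nabla\phi|^2$ map $Q$ into $\cN$.

\begin{lem}[Modulation]\label{l:mod}
There are $C^1$ functions $p,a$ on $[t_0,T)$ such that $\la\simeq\|\nabla u\|_2^{-1}$ and
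\[
u=G_pv,\qquad v=Q+\ve,\qquad \ve=a\rho+g,\qquad g\in X .
\]
Define
\[
\delta:=\la+|b|+|\beta|+\|Dg\|_2,\qquad \sg:=\|e^{i\phi}g\|_{H^1_{-d}}\lesssim\|Dg\|_2,\qquad
\sx:=|a|+\sg .
\]
Then $\delta+\|\ve\|_2=o(1)$, and
\begin{gather}
|a|\lesssim\delta^2,\qquad |\om_0|+|\om_1|+|\om_2|+|\om_3-4a|+|\om_4|+|a_s|\lesssim\sx^2,\label{eq:mod}\\
2\la^2E(u)=\tfrac\kappa4b^2+M(Q)|\beta|^2-\kappa a+\|Dg\|_2^2-\ang{Vg,g}+o(1)\delta^2,\label{eq:energy}\\
\tfrac\kappa4\om_3=\kappa a+W(g)+\ang{Vg,g}+o(1)\delta^2 .\label{eq:om3}
\end{gather}
Moreover,
\begin{equation}\label{eq:g}
g_s=(\cA+\Omega)g+iN(g)+\chi_1+J_1,
\end{equation}
where $\chi_1\in\cN$ is $O(\sx^2)$, and $J_1$ is $O(|a|\sx)$ in $L^2_n$ for every $n$.
\end{lem}

\begin{proof}
We use the variational characterization of $Q$ \cite{W1,MR1}. It states that if $w$ satisfies
\eqref{eq:mass}, $\|\nabla w\|_2=\|\nabla Q\|_2$ and $E(w)\le\eta$, then $w$ is $o(1)$-close in $H^1$ to
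$Q$, up to a translation and a phase. This applies to a rescaling of $u(t)$ for $t$ near $T$.
The $p$-derivatives of $G_pQ$ at the identity, together with $\rho$, form a basis of $\cN$.
The implicit function theorem therefore provides $p$ and $a$, with
$\delta+|a|+\|\ve\|_2=o(1)$.

We expand $2\la^2E(u)=\|Dv\|_2^2-2\int F(v)$. Since $E(Q)=0$, the term of order zero is
$\frac\kappa4b^2+M(Q)|\beta|^2$. The linear term is
\[
-2\ang{Q+(D^2-\Delta)Q,\ve}=-\kappa a+O(|a|\delta^2).
\]
The quadratic term is $\|Dg\|_2^2-\ang{Vg,g}+o(1)|a|$. The rest is bounded by
$\int|\ve|^{2+\alpha}\lesssim\|\ve\|_2^\alpha\|D\ve\|_2^2$. This gives first $|a|\lesssim\delta^2$, and
then \eqref{eq:energy}.

By \eqref{eq:conj},
\begin{equation}\label{eq:v}
\ve_s=v_s=i(\Delta v-v+f(v))+\Omega v=\cA\ve+\Omega Q+\Omega\ve+iN(\ve).
\end{equation}
Let $\chi_1:=\Omega Q+a\cA\rho-a_s\rho$. Up to fixed factors, its coordinates in $\cN$ are the
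quantities in the second part of \eqref{eq:mod}. Applying $1-P$ to \eqref{eq:v} gives
$\chi_1=-(1-P)(\Omega\ve+iN(\ve))$. Hence \eqref{eq:f1} yields
$|\chi_1|\lesssim(|\chi_1|+|a|)\sx+\sx^2$, which proves \eqref{eq:mod}. Equation \eqref{eq:g} holds
with $J_1:=a\Omega\rho+i(N(\ve)-N(g))$, and by \eqref{eq:f1}
\begin{equation}\label{eq:Na}
|N(\ve)-N(g)|\lesssim|a|Q^\theta(|a|+|g|).
\end{equation}

Finally, pairing \eqref{eq:v} with $i\La Q$ gives
$\frac\kappa4\om_3=\kappa a+\ang{N(\ve),\La Q}+O(\delta^3)$. We use \eqref{eq:Na}, \eqref{eq:f3} and the
identity $f''(Q)\La Q=y\cdot\nabla V+2V$ to obtain \eqref{eq:om3}.
\end{proof}

Let $k:=e^{i\phi}g$. Since $|e^{i\phi}-1|\lesssim\delta\ang y^2$, we have
$\|(1-P)k\|_2\lesssim\delta\sg$. For the same reason, the values of a localized form at $k$ and at $g$
differ by $O(\delta\sg^2)$. We apply \eqref{eq:coerH} and \eqref{eq:coerT} to $Pk$. With
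$\cT_D:=-D^2+\cV$, this gives
\begin{equation}\label{eq:coerD}
\|Dg\|_2^2+W(g)-B'(g)\cA g\gtrsim\|Dg\|_2^2,\qquad \ang{\cT_Dg,g}\gtrsim\|Dg\|_2^2 .
\end{equation}

\subsection{Consequences of Theorem~\ref{t:MR}}
By \eqref{eq:lower} we have $\la\lesssim T-t$, so $\int^T\la^{-1}dt=\infty$. We write $[s_0,\infty)$ for
the range of $s$. The next lemma is a version of the local virial argument of \cite{MR1,Rap}.

\begin{lem}\label{l:apriori}
For $t_0$ close enough to $T$ and $t,t'\in[t_0,T)$,
\[
\delta\lesssim\la+\|Dg\|_2,\qquad \int_{s_0}^\infty\delta^2\,ds<\infty,\qquad
\la(t')\lesssim\la(t)+|t-t'| .
\]
\end{lem}

\begin{proof}
We eliminate $a$ between \eqref{eq:energy} and \eqref{eq:om3}, and use \eqref{eq:omega}:
\[
\tfrac\kappa4b_s=M(Q)|\beta|^2+\|Dg\|_2^2+W(g)-2\la^2E(u)+o(1)\delta^2 .
\]
Let $\tilde b:=b-\frac4\kappa B(g)=b+O(\sg^2)$. By \eqref{eq:g} and \eqref{eq:f1},
$\frac d{ds}B(g)=B'(g)\cA g+O(\delta^3)$. Thus \eqref{eq:coerD} gives
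\begin{equation}\label{eq:btilde}
\tilde b_s\ge c\big(|\beta|^2+\|Dg\|_2^2\big)-C\la^2-o(1)\tilde b^2,\qquad
\frac{\la_s}\la=-\tilde b+O(\delta^2).
\end{equation}
Introduce the time $\varsigma:=\int\la^{-1}dt$, which ranges over a half-line. Then
\[
\frac d{d\varsigma}\Big(\frac{\tilde b}\la\Big)\ge\frac12\Big(\frac{\tilde b}\la\Big)^2-C .
\]
A function satisfying this inequality on a half-line is eventually bounded in absolute value by
$2\sqrt C$. Hence $|\tilde b|\lesssim\la$. Since $\int\la^2ds=T-t_0$, integrating \eqref{eq:btilde}
shows that $\delta\in L^2_s$.

The rescaled momentum is $\operatorname{Im}\int\bar vDv=M(Q)\beta+O(|a|+\|Dg\|_2)$, and it is $O(\la)$.
This gives $\delta\lesssim\la+\|Dg\|_2$. Finally, the function
$\la\exp\int_s^\infty(\la_s/\la+\tilde b)\,ds$ is comparable to $\la$, and its $t$-derivative is
$O(|\tilde b|/\la)=O(1)$.
\end{proof}

\subsection{Strichartz estimates}
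The next proof compares the modulated and the unmodulated free propagators. This idea is due to
Beceanu \cite{Bec}.

\begin{prop}\label{p:str}
Let $k\in C([s_0,s_1],X\cap L^2)$ solve $k_s=(\cA+\Omega)k+J$. Then, uniformly in $s_1$,
\[
\|k\|_{L^\infty_sL^2}+\|k\|_{L^2_sL^{2^*}}\lesssim\|k(s_0)\|_2+\|J\|_{L^2_sL^{2_*}} .
\]
\end{prop}

\begin{proof}
Primes denote values at time $s'$. By \eqref{eq:conj}, the propagator of $\cA_0+\Omega$ is
$U(s,s')=G_p^{-1}e^{i(t-t')\Delta}G_{p'}$. The norms in the statement are invariant under this change
of variables, so $U$ satisfies the endpoint Strichartz estimates \cite{KT}. Its kernel is
\[
\Big(\frac{\la\la'}{4\pi i(t-t')}\Big)^{\frac d2}
\exp i\Big(\gamma'-\gamma+\phi'(y')-\phi(y)+\frac{|z-z'+\la y-\la'y'|^2}{4(t-t')}\Big).
\]
Let $K(s,s')$ be the norm of $U(s,s')-e^{(s-s')\cA_0}$ from $L^2_d$ to $L^2_{-d}$. We claim that
\begin{equation}\label{eq:schur}
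\sup_s\int K(s,s')\,ds'+\sup_{s'}\int K(s,s')\,ds=o(1).
\end{equation}

Fix $L\gg1$. The region $|s-s'|\le1/L$ contributes $O(1/L)$. On $|s-s'|\le L$, formulas
\eqref{eq:omega} and \eqref{eq:mod} show that the quantities
\[
\frac{\la'}\la-1,\qquad \frac{z-z'}\la,\qquad \gamma-\gamma'-(s-s'),\qquad \frac{t-t'}{\la^2}-(s-s')
\]
are $o(1)$, as are $b$ and $\beta$. For $1/L\le|s-s'|\le L$ the two kernels are therefore bounded, and
close on compact sets. Taking Hilbert--Schmidt norms gives $K=o(1)$ there.

If $|s-s'|\ge L$, then $|t-t'|\ge L\la^2/2$. The operator $e^{(s-s')\cA_0}$ contributes
$O(L^{1-d/2})$. By Lemma~\ref{l:apriori}, the contribution of $U$ is bounded by
\[
\la^{\frac d2}\int_{|t-t'|\ge L\la^2/2}(\la+|t-t'|)^{\frac d2-2}|t-t'|^{-\frac d2}\,dt'
\lesssim L^{1-\frac d2}+\la^{\frac d2-2}L^{-1}\lesssim L^{-1}.
\]
These bounds are symmetric in $s$ and $s'$, so \eqref{eq:schur} is proved.

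Let $\Theta$ be the right-hand side of the desired estimate, and let $\|\cdot\|_\circ$ be the norm
of $L^2_sL^2_{-d}$. Define $k_0(s):=\int_{s_0}^se^{(s-s')\cA_0}\,iVk(s')\,ds'$. Duhamel's formula for $U$,
\eqref{eq:schur} and Schur's test give
\[
\|k-k_0\|_\circ\le C\Theta+o(1)\|k\|_\circ .
\]
On the other hand $\p_sk_0=\cA k_0+iV(k-k_0)$, so $\|Pk_0\|_\circ\lesssim\|k-k_0\|_\circ$ by
Lemma~\ref{l:decay}. Since $k=Pk_0+P(k-k_0)$, we conclude that $\|k\|_\circ\lesssim\Theta$.
It remains to apply the Strichartz estimates for $U$ with the source $iVk+J$.
\end{proof}

\subsection{Regularity of the remainder}
Define
\[
Y:=\la^2G_p^{-1}\p_tu=i(D^2v+f(v)),\qquad Z:=iv-\cR g=i(Q+a\rho)-\cK g,\qquad h:=P(Y-Z).
\]
The errors below are measured by
\[
\sff:=\sg^{1+\theta}+\delta^\alpha\sg+\delta^3 .
\]
Since $\alpha\le1$ and $|a|\lesssim\delta^2$, we have $\delta\sx\lesssim\sff$.

\begin{lem}\label{l:h}
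We have $\|(1-P)(Y-Z)\|_2\lesssim\delta$. For every $c_0>0$ and almost every $s$,
\begin{equation}\label{eq:hbounds}
\delta^2\lesssim\la^2+\|h\|_2,\qquad \sg^2\lesssim\delta\|h\|_{2^*}+\delta^4,\qquad
\sff\le c_0\|h\|_{2^*}+C(c_0)\delta^3 .
\end{equation}
\end{lem}

\begin{proof}
From the definitions,
\[
Y-Z=i(D^2-\Delta)(Q+a\rho)+a\cA\rho-i\cT_Dg+iN(\ve).
\]
The functions $i(D^2-\Delta)Q$ and $a\cA\rho$ lie in $\cN$ and are $O(\delta)$. Since $i\cT g\in X$,
we have $(1-P)i\cT_Dg=O(\delta\sg)$. By \eqref{eq:f1}, $(1-P)iN(\ve)=O(\sx^2)$. This proves the first
claim. Together with \eqref{eq:Na} it also gives
\begin{equation}\label{eq:hT}
h=-i\cT_Dg+iN(g)+O(\delta\sx)\qquad\text{in }L^2\cap L^{2^*}.
\end{equation}
We pair \eqref{eq:hT} with $ig$. By \eqref{eq:coerD} and
$|\ang{N(g),g}|\lesssim\|g\|_2^\alpha\|Dg\|_2^2$, we get $\|Dg\|_2^2\lesssim\|h\|_2+o(1)\delta^2$.
The first bound in \eqref{eq:hbounds} now follows from Lemma~\ref{l:apriori}.

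Let $k:=e^{i\phi}g$ and $\st:=\|\cT k\|_{2^*}$, which is finite for almost every $s$. We may assume
$\sg\ne0$. Apply \eqref{eq:ell1} with $R^{d/2-1}$ equal to a large multiple of $\delta/\sg$. The last
two terms are absorbed, and we obtain
\begin{equation}\label{eq:interp}
\sg\lesssim\delta^\theta\,\st^{1-\theta}.
\end{equation}
Since $\sg\lesssim\delta$ and $\frac1{1-\theta}\le2$, this implies $\sg^2\lesssim\del\st$, where $\del:=\delta$. By Young's inequality, \eqref{eq:interp} also implies
\begin{equation}\label{eq:young}
\sg^{1+\theta}\le c_0\st+C(c_0)\delta^{1+\frac d2},\qquad
\delta^\alpha\sg\lesssim\delta^{3\theta}\st^{1-\theta}\le c_0\st+C(c_0)\delta^3 .
\end{equation}
Here $1+\frac d2\ge3$ because $d\ge4$. Hence $\sff\le c_0\st+C(c_0)\delta^3$ for every $c_0>0$.

Finally $e^{-i\phi}\cT k=\cT_Dg+O(\delta\sg)$ in $L^{2^*}$. By \eqref{eq:hT}, \eqref{eq:f1} and
\eqref{eq:ell2},
\[
\st\le\|h\|_{2^*}+C\big(\delta^{3\theta}\st^{1-\theta}+\sff\big).
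\]
Using \eqref{eq:young} we conclude that $\st\lesssim\|h\|_{2^*}+\delta^3$. The last two bounds in
\eqref{eq:hbounds} follow.
\end{proof}

\begin{prop}\label{p:H2}
We have
\[
\sup_{s\ge s_0}\la^{-2}\|h\|_2+\big\|\la^{-2}h\big\|_{L^2_s([s_0,\infty),L^{2^*})}<\infty .
\]
Consequently, with constants that may depend on $u$, we have $\delta\lesssim\la$,
$\sff\lesssim\|h\|_{2^*}+\la^3$, and
\begin{equation}\label{eq:nu}
\nu:=1+\la^{-4}\sg^2+\la^{-6}\|h\|_{2^*}^2\quad\text{satisfies}\quad\int_{t_0}^T\nu\,dt<\infty .
\end{equation}
\end{prop}

\begin{proof}
Let $\cD:=\p_s-\cA-\Omega-i(f'(v)-V)$. By \eqref{eq:conj}, this is the linearized equation around $u$,
written in the moving frame. Both $\p_tu$ and $iu$ solve that equation, so
$\cD(\la^{-2}Y)=0$ and $\cD(iv)=0$.

We claim that
\begin{equation}\label{eq:DZ}
\|\cD Z\|_{2_*}\lesssim\sff .
\end{equation}
Since $\cR$ commutes with $\cA$ on $X$, equation \eqref{eq:g} gives
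\[
\cD Z=-\cD\cR g=-\cR\big(iN(g)+\chi_1+J_1\big)+[\Omega,\cK]g+i(f'(v)-V)\cR g .
\]
In particular, the terms of order zero and one in $g$ have cancelled. We now insert $\cR=i+\cK$.
The identity $f'(g)(ig)=if(g)$ cancels the terms which are not localized, and leaves
\begin{align*}
\cD Z={}&N_0(g)+i\big(f'(v)-V-f'(g)\big)(ig)-\cK\,iN(g)+i(f'(v)-V)\cK g\\
&-\cR(\chi_1+J_1)+[\Omega,\cK]g .
\end{align*}
By \eqref{eq:f2}, the first two terms are bounded pointwise by
$Q^\theta|g|^{1+\theta}+|a\rho|^\alpha|g|$. By \eqref{eq:f1}, Lemma~\ref{l:R} and Sobolev's embedding,
the next two are $O(\sx^\alpha\sg)$ in $L^{2_*}$. The last two are $O(\sx^2)$. This proves \eqref{eq:DZ}.

Write $Y-Z=h+\chi$, where $\chi\in\cN$ is $O(\delta)$ by Lemma~\ref{l:h}. We apply $P$ to the identity
\[
\la^2\cD\big(\la^{-2}(Y-Z)\big)=-\cD Z+2\frac{\la_s}\la Z .
\]
This gives $(\p_s-\cA-\Omega)(\la^{-2}h)=\la^{-2}J$, with
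\[
J=[P,\Omega]h+P\Omega\chi+Pi(f'(v)-V)(h+\chi)-P\cD Z+2\frac{\la_s}\la PZ .
\]
We estimate each term in $L^{2_*}$. We have $|\om|\lesssim\delta^2$ and
$\|f'(v)-V\|_{d/2}\lesssim\|\ve\|_2^\alpha$, so the terms containing $h$ are $o(1)\|h\|_{2^*}$.
By \eqref{eq:f1}, the terms containing $\chi$ are $O(\delta^3+\delta\sx)$. Since $P(iQ)=0$, the last term
is $O(\delta\sx)$. By \eqref{eq:DZ} and \eqref{eq:hbounds},
\[
\|J\|_{2_*}\lesssim(o(1)+c_0)\|h\|_{2^*}+C(c_0)\,\delta\,(\la^2+\|h\|_2).
\]

Let $\mathcal Y$ be the norm of $\la^{-2}h$ in $L^\infty_sL^2\cap L^2_sL^{2^*}$ over $[s_0,s_1]$.
It is finite by the local theory. Proposition~\ref{p:str} yields
\[
\mathcal Y\lesssim\|\la^{-2}h(s_0)\|_2+(o(1)+c_0)\mathcal Y
+C(c_0)\|\delta\|_{L^2([s_0,\infty))}(1+\mathcal Y).
\]
We fix $c_0$ small. By Lemma~\ref{l:apriori}, we can then take $t_0$ so close to $T$ that the terms
with $\mathcal Y$ on the right are absorbed. Thus $\mathcal Y$ is bounded independently of $s_1$.

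The bounds on $\delta$ and $\sff$ follow from \eqref{eq:hbounds}. So does the inequality
$\sg^2\lesssim\la\|h\|_{2^*}+\la^4$. Hence
\[
\int\nu\,dt=\int\la^2\nu\,ds\lesssim\int\big(\la^2+\|\la^{-2}h\|_{2^*}^2\big)\,ds<\infty .\qedhere
\]
\end{proof}

\section{The proof of the classification}

Constants may now depend on $u$. By Proposition~\ref{p:H2} and \eqref{eq:mod},
\begin{equation}\label{eq:sizes}
|b|+|\beta|+\|Dg\|_2\lesssim\la\lesssim T-t,\qquad |a|\lesssim\la^2,\qquad \sx^2\lesssim\nu\la^4 .
\end{equation}

\subsection{Analysis of the refined mass}
Let
\[
F_0(g):=\int\Big(F(Q+g)-F(Q)-F(g)\Big)-\ang{f(Q),g}-\tfrac12\ang{Vg,g}.
\]
The gradient of $F_0$ is $N_0(g)$, so $|F_0(g)|\lesssim\sg^{2+\theta}$ by \eqref{eq:f2}.
With $\cM$ as in \eqref{eq:Mdef}, we define the \emph{refined mass}
\begin{equation}\label{eq:m}
m:=M(u)-M(Q)-\cM(g)+2F_0(g).
\end{equation}
Since $M(u)=\|Q+a\rho+g\|_2^2$, the term $\|g\|_2^2$ cancels, and
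\begin{equation}\label{eq:ma}
m=\kappa a-\ang{\cK g,ig}+2F_0(g)+O(|a|\sx)=\kappa a+O(\sx^2).
\end{equation}

\begin{prop}\label{p:m}
For almost every $t\in[t_0,T)$ we have $|m_t|\lesssim\nu\la^4$.
\end{prop}

We first show that this estimate determines the rate of concentration.

\begin{cor}\label{c:rate}
Let $r(t):=\int_t^T\nu(t')(T-t')\,dt'$. There exists $\ell>0$ such that
\[
\la(t)^2=\ell^2(T-t)^2\big(1+O(r(t))\big).
\]
\end{cor}

\begin{proof}[Proof of Corollary~\ref{c:rate} assuming Proposition~\ref{p:m}]
Set
\[
I:=\la^2,\qquad e:=I^{-1}\Big(b^2-\frac4\kappa m\Big).
\]
By \eqref{eq:sizes} and \eqref{eq:ma}, the function $e$ is bounded. By \eqref{eq:mod},
$\om_1$ and $\om_3-\frac4\kappa m$ are $O(\nu I^2)$. Hence \eqref{eq:omega} gives
\begin{equation}\label{eq:ode1}
I_t=-2b+O(\nu I^2),\qquad b_t=-e+O(\nu I).
\end{equation}
In $e_t=I^{-1}(2bb_t-eI_t-\frac4\kappa m_t)$ the terms $\mp2be$ cancel. By Proposition~\ref{p:m},
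\begin{equation}\label{eq:ode2}
|e_t|\lesssim\nu\,(|b|+I).
\end{equation}

The vector $\Xi:=(I,b,e)$ therefore satisfies $|\Xi_t|\lesssim\nu|\Xi|$, with $\nu\in L^1$.
It has a limit as $t\to T$. Since $I>0$, Gronwall's lemma shows that this limit is not zero.
But $I$ and $b$ tend to zero, so $e\to e^*\ne0$. We integrate \eqref{eq:ode2} and then
\eqref{eq:ode1} from $T$, using \eqref{eq:sizes}:
\[
e=e^*+O(r),\qquad b=(T-t)\big(e^*+O(r)\big),\qquad I=(T-t)^2\big(e^*+O(r)\big).
\]
As $r\to0$ and $I>0$, we have $e^*>0$. We take $\ell:=\sqrt{e^*}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:m}]
We differentiate $\cM(g)$ using \eqref{eq:g}. The term $\cA g$ does not contribute, because $\cM$ is
conserved by the linear flow. The term $\chi_1$ does not contribute, because $\cR g\in X$.
Since $\Omega$ is skew-symmetric and $\ang{ig,f(g)}=0$, we obtain
\[
\frac d{ds}\cM(g)=-2\ang{\cR g,N_0(g)}-2\ang{\cK g,f(g)}+2\ang{\cK g,i\Omega g}+2\ang{\cR g,iJ_1}.
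\]
To justify this computation, one treats the two terms of \eqref{eq:Mdef} separately. The first is
the mass of $G_pg$, and the second is localized. The mass $M(u)$ is constant, so
\begin{equation}\label{eq:ms}
m_s=2\ang{N_0(g),g_s+\cR g}+2\ang{\cK g,f(g)}-2\ang{\cK g,i\Omega g}-2\ang{\cR g,iJ_1}.
\end{equation}
By Lemma~\ref{l:R}, the last three terms are $O(\sg^{2+\alpha}+\delta^2\sx^2)=O(\sff^2)$.

For the first term, note that \eqref{eq:v} can be written as
\[
v_s=(Y-Z)-\cR g+\big(\Omega-i(D^2-\Delta)\big)v .
\]
We apply $P$. Since $g_s=Pv_s$, and the last operator maps $Q$ into $\cN$, we get
\[
g_s+\cR g=h+P\big(\Omega-i(D^2-\Delta)\big)\ve=h+O(\delta\sx)\qquad\text{in }L^2_{-d-3}.
\]
By \eqref{eq:f2} and $2(1+\theta)\le2^*$, we have $\|N_0(g)\|_{L^2_{d+3}}\lesssim\sg^{1+\theta}$.
Thus the first term of \eqref{eq:ms} is $O(\sff\|h\|_{2^*}+\sff^2)$. By Proposition~\ref{p:H2},
\[
|m_s|\lesssim\|h\|_{2^*}^2+\la^6\le\nu\la^6 .
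\]
Since $m_t=\la^{-2}m_s$, the proposition follows.
\end{proof}

\subsection{The proof of Theorem~\ref{t:main}}
By \eqref{eq:sizes}, $\la\|\nabla u\|_2=\|Dv\|_2\to\|\nabla Q\|_2$. Hence \eqref{eq:rate} follows from
Corollary~\ref{c:rate}.

We next identify $\tilde S$. Let $\xi:=\beta/\la$. By \eqref{eq:omega}, \eqref{eq:mod},
\eqref{eq:sizes} and Corollary~\ref{c:rate},
\[
\xi_t=O(\nu\la),\qquad z_t=2\xi+O(\nu\la^3),\qquad
\gamma_t=\frac1{\ell^2(T-t)^2}+O\Big(\frac{r(t)}{(T-t)^2}+\nu\Big).
\]
The last error is integrable, by Fubini's theorem and \eqref{eq:nu}. So there are constants
$\xi^*,x^*,\gamma^*$ such that
\[
z=x^*-2\xi^*(T-t)+o(T-t),\qquad \gamma=\gamma^*+\frac1{\ell^2(T-t)}+o(1)\qquad\text{as }t\to T .
\]
With $\tau:=T-t$, define $\tilde S:=G_{\tilde p}Q$, where
\[
\tilde p:=\Big(\ell\tau,\ \ell^2\tau,\ \ell\tau\xi^*,\ x^*-2\tau\xi^*,\
\gamma^*+\frac1{\ell^2\tau}-\tau|\xi^*|^2\Big).
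\]
This is the solution $S$ after a rescaling, a boost, translations and a phase rotation.
The asymptotics above, together with $b,\beta\to0$, give $\|G_pQ-\tilde S\|_2\to0$.

It remains to show that $\tilde u:=u-G_pQ$ converges in $L^2$. By \eqref{eq:sizes}, it is bounded in
$H^1$. Let $\psi$ be a smooth function which vanishes near $x^*$ and equals $1$ outside a ball.
Then $\psi G_pQ\to0$ in $H^1$. By \eqref{eq:nls}, $\psi\p_tu$ is bounded in $H^{-1}$. Hence $\psi\tilde u$
converges in $H^{-1}$, and by interpolation in $L^2$. By Hardy's inequality, the $L^2$ norm of
$\tilde u$ on a ball of radius $R$ is $O(R)$, uniformly in time. Therefore $\tilde u$ converges in $L^2$
to some $u^*\in H^1$, and \eqref{eq:BW} holds.\qed

\subsection{The proof of Theorem~\ref{t:class}}
If $T<\infty$, Theorem~\ref{t:main} gives (1) or (2). Suppose that $T=\infty$, and let $w:=\mathcal Cu$.
The transformation $\mathcal C$ is unitary on each time slice. It maps free waves to free waves, and it
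preserves the space-time norm $L^{2+\alpha}_{t,x}$. By our assumptions,
$w(0)=e^{-i|x|^2/4}u_0\in H^2$. By uniqueness and persistence of regularity \cite{Caz}, $w$ is an
$H^2$ solution on $[0,1)$, and it satisfies \eqref{eq:mass}. Moreover,
\begin{equation}\label{eq:pot}
\int F\Big(u\Big(\frac t{1-t}\Big)\Big)=(1-t)^2\int F(w(t))
=(1-t)^2\Big(\frac12\|\nabla w(t)\|_2^2-E(w)\Big).
\end{equation}
By Theorem~\ref{t:main}, there are three cases.

If $w$ extends beyond $t=1$, then $u\in L^{2+\alpha}([0,\infty)\times\R^d)$. Hence $u$ scatters
\cite{Caz}, which is (3).

If $w$ blows up at $t=1$ according to \eqref{eq:loglog}, then \eqref{eq:pot} gives (5).

Otherwise $w(t)-\tilde S(t)-e^{i(t-1)\Delta}w^*\to0$ in $L^2$ as $t\to1$, for some $w^*\in H^1$.
The function $\mathcal C^{-1}\tilde S$ is a soliton, with scale $\ell$, velocity $x^*$ and initial
position $x^*-2\xi^*$. Applying $\mathcal C^{-1}$ gives (4).

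In all three cases the right-hand side of \eqref{eq:pot} is bounded. By conservation of energy, $u$ is
bounded in $H^1$. Finally, the three cases exclude one another. Indeed, $\int F(u(t))$ is integrable in
time in case (3), has a positive limit in case (4), and tends to zero without being integrable in
case (5).\qed

\end{document}
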